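\documentclass[12pt,centertags,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\supp}{{\rm supp}}
\newcommand{\ddc}{dd^c}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}

\title{Stability and bifurcations for H\'enon-Sibony maps of $\C^k$}
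\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a holomorphic family of H\'enon-Sibony maps of $\C^k$, in any dimension, and let $L$ be the sum of the positive Lyapunov exponents of the equilibrium measure. We prove that four properties are equivalent: $L$ is pluriharmonic; the equilibrium measure moves holomorphically; no saddle attached to this measure bifurcates; asymptotically all periodic points move holomorphically as saddles. We also prove that $L$ is H\"older continuous and that the parameters with a neutral cycle equidistribute exponentially fast towards $\ddc L$.
\end{abstract}

\maketitle

\section{Introduction and main results}

A polynomial automorphism $f$ of $\C^k$ defines a birational map of $\P^k$. Write $I_+$ and $I_-$ for the indeterminacy sets of $f$ and $f^{-1}$. Following \cite{Si}, we call $f$ a \textit{H\'enon-Sibony map} when these two subsets of the hyperplane at infinity are non-empty and disjoint.

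\medskip

We begin with some standard facts, for which we refer to \cite{DS09,DS16,Si}. Let $d_+,d_-\geq 2$ be the degrees of $f$ and $f^{-1}$. There are positive integers $p,q$ with $p+q=k$ such that
$$\dim I_-=p-1,\qquad \dim I_+=q-1,\qquad D:=d_+^p=d_-^q.$$
The \textit{Green functions} $G^\pm:=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic (p.s.h.), and $G^\pm\circ f^{\pm1}=d_\pm G^\pm$. Their zero sets $K_\pm$ consist of the points with bounded forward, respectively backward, orbit. Put $T_\pm:=\ddc G^\pm$. On $\C^k$, the currents $T_+^p$ and $T_-^q$ are supported in $K_+$ and $K_-$. The \textit{equilibrium measure} $\mu:=T_+^p\wedge T_-^q$ is a mixing probability measure on the compact set $K:=K_+\cap K_-$. It has $p$ positive and $q$ negative Lyapunov exponents \cite{DT}. The map $f^n$ has $D^n$ fixed points, counted with multiplicity.

\medskip

For a single map, the statistics of $\mu$ are by now well understood. Exponential mixing was obtained by Dinh \cite{Di} for smooth observables and by Wu \cite{Wu} for p.s.h.\ ones. Mixing of all orders and the central limit theorem are in \cite{BiD,VW}. Periodic points equidistribute towards $\mu$ by \cite{DS16}; see \cite{DDK} for quantitative results when $k=2$.

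The next question is how this picture changes with the map. For rational maps of $\P^1$, the answer is the stability theory of Lyubich \cite{Ly} and Ma\~n\'e-Sad-Sullivan \cite{MSS}, together with DeMarco's theorem \cite{DeM} that stability means harmonicity of the Lyapunov exponent. Berteloot-Bianchi-Dupont \cite{BBD} built such a theory for endomorphisms of $\P^k$; see also Bianchi-Ji-Xie \cite{BJX}. For H\'enon maps of $\C^2$, Bedford-Smillie \cite{BS} expressed the exponent through critical points in unstable manifolds, and Dujardin \cite{Du} proved its continuity. Dujardin-Lyubich \cite{DL} and Berger-Dujardin \cite{BD} developed a notion of stability based on saddles.

To our knowledge, no such theory is available for H\'enon-Sibony maps when $k\geq3$, and this is the case we have in mind. There are two obstacles. An automorphism has no critical set, so the sum of the positive exponents is not the integral of a p.s.h.\ function as it is in \cite{BBD}. Moreover, a saddle can change its index without becoming a sink or a source, so its bifurcation need not create a Fatou component.

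\medskip

A \textit{holomorphic family} $(f_\lambda)_{\lambda\in\Lambda}$ consists of H\'enon-Sibony maps with the same degrees $d_\pm$, whose coefficients are holomorphic on a connected complex manifold $\Lambda$. Let $\mu_\lambda$ be the equilibrium measure of $f_\lambda$ and $L(\lambda)$ the sum of its positive Lyapunov exponents.

By a \textit{saddle} we mean a hyperbolic periodic point $x$ with exactly $p$ expanding eigenvalues. We call it a \textit{Green saddle} if neither of the measures
$$m^u:=\big(\ddc G^+|_{W^u(x)}\big)^p\qquad\text{and}\qquad m^s:=\big(\ddc G^-|_{W^s(x)}\big)^q$$
is zero. Green saddles lie in $\supp(\mu)$, and all but an exponentially small proportion of the periodic points are Green saddles; see Lemma \ref{bowen} and Proposition \ref{periodic}.

The family acts on the space $\Oc(\Lambda,\C^k)$ of holomorphic maps, or \textit{graphs}, by $(f\gamma)(\lambda):=f_\lambda(\gamma(\lambda))$. As in \cite{BBD}, an \textit{equilibrium web} on $\Lambda$ is an invariant probability measure with compact support in $\Oc(\Lambda,\C^k)$ whose image under $\gamma\mapsto\gamma(\lambda)$ is $\mu_\lambda$ for every $\lambda$. Our main result is the following.

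\begin{theorem}\label{main}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of H\'enon-Sibony maps of $\C^k$, with $\Lambda$ simply connected. The following properties are equivalent.
\begin{enumerate}
\item The function $L$ is pluriharmonic.
\item There is an equilibrium web on $\Lambda$.
\item Every Green saddle of every map in the family extends to a graph $x$ such that $x(\lambda)$ is a saddle of $f_\lambda$ for all $\lambda\in\Lambda$.
\item As $n\to\infty$, there are $D^n-o(D^n)$ graphs $x$ such that $f^nx=x$ and $x(\lambda)$ is a saddle of $f_\lambda$ for all $\lambda\in\Lambda$.
\end{enumerate}
\end{theorem}

We call such a family \textit{stable}. No assumption is made on the Jacobian, on resonances, or on the position of the family in the space of all maps.

\begin{remark}\rm
When $k=2$, every saddle is Green. In higher dimension the restriction is meaningful. Take two H\'enon maps of the same degree, one with a sink and the other with a source. These two points form a saddle of the product map which is not Green.
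\end{remark}

The second result concerns arbitrary families. Define
$$Q_n(\lambda,w):=\prod_{f_\lambda^n(x)=x}\det\big(w-Df^n_\lambda(x)\big)\quad\text{and}\quad L_n(\lambda):=\frac1{nD^n}\int_0^{2\pi}\log|Q_n(\lambda,e^{it})|\,\frac{dt}{2\pi},$$
where the fixed points are counted with multiplicity.

\begin{theorem}\label{lyap}
In any holomorphic family of H\'enon-Sibony maps, $L$ is p.s.h.\ and locally H\"older continuous. On each compact subset of $\Lambda$ we have $|L_n-L|\leq C\theta^n$ for some $C>0$ and $0<\theta<1$. In particular,
$$\frac1{nD^n}\int_0^{2\pi}\big[Q_n(\,\cdot\,,e^{it})=0\big]\,\frac{dt}{2\pi}\longrightarrow\ddc L$$
exponentially fast on $\Cc^2$ test forms.
\end{theorem}

So the \textit{bifurcation locus}, that is, the set of parameters with no stable neighborhood, is the support of $\ddc L$. The two theorems show that the bifurcation of one Green saddle forces a mass of order $nD^n$ of bifurcations among the points of period $n$. Our last result describes the motion in a stable family.

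\begin{theorem}\label{motion}
Assume that the equivalent properties of Theorem \ref{main} hold.
\begin{enumerate}
\item[(a)] The equilibrium web is unique, and it gives full mass to an invariant set of pairwise disjoint graphs. Thus the systems $(f_\lambda,\mu_\lambda)$ are conjugated by a holomorphic motion of sets of full measure.
\item[(b)] Every transverse homoclinic point of a Green saddle extends over $\Lambda$ as a transverse homoclinic point.
\end{enumerate}
\end{theorem}

Here is the plan of the proof. The observable behind $L$ is the logarithm of the derivative along the unstable bundle. It is only measurable on $\C^k$, so the results of \cite{VW,Wu} do not apply to it. On the image of a $p$-plane by $f^n$, however, it becomes a difference of p.s.h.\ functions whose mass has the right order. This gives exponential tails for the Oseledets splitting in Section \ref{s2}.

In Section \ref{s3} we close up orbits with exponentially small random errors. The resulting measures are Monge-Amp\`ere measures with explicit potentials, and their Jacobians compute $L$ with exponential precision. If $L$ is pluriharmonic, this precision leaves almost no room for ramification over the parameter space, and we get a web. Finally, Green saddles are characterized by the mass of their Bowen balls. A web transports this mass, which keeps their eigenvalues away from the unit circle.

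\section{Estimates on the Oseledets splitting}\label{s2}

In this section and the next, $\lambda$ varies in a small neighborhood $\Lambda_0$ of a given parameter $\lambda_0$, and we omit it from the notation. The constants $C>0$ and $0<\theta<1$ may change from line to line. They do not depend on $\lambda$ or on the integers $n,\ell,m,T$. We normalize $\ddc$ so that the Fubini-Study form is $\omega=\ddc\varrho$ with $\varrho:=\frac12\log(1+\|z\|^2)$.

For $f=f_{\lambda_0}$, there are open sets $U\supset\overline K_+$ and $V\supset\overline K_-$ of $\P^k$ with
$$f^{-1}(\overline U)\subset U,\qquad f(\overline V)\subset V,\qquad\overline U\cap\overline V\subset\C^k,$$
see \cite{Di,Si}. Each compact subset of $\P^k\setminus I_+$ is sent into $V$ by an iterate of $f$. The displayed inclusions persist for $\lambda\in\Lambda_0$, and also after composing $f^{\pm1}$ with small translations.

The function $\varrho\circ f-d_+\varrho$ is smooth near $\overline V$. So the usual series for $g:=G^+-\varrho$ shows that $g$ is bounded and $\alpha$-H\"older on $\overline V$ for some $\alpha>0$, uniformly in $\lambda$. The same holds for $G^--\varrho$ on $\overline U$. Hence $G^\pm$ are uniformly $\alpha$-H\"older on bounded sets.

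\begin{lemma}\label{bounded}
There is $R>0$ such that every bounded sequence $(x_j)_{j\in\Z}$ satisfying $\|x_{j+1}-f(x_j)\|\leq1$ for all $j$ lies in the ball $\B_R$. If these errors are small enough, it lies in a fixed compact subset of $U\cap V$.
\end{lemma}

\begin{proof}
As $I_+\cap I_-=\varnothing$, we have $\max\{\|f(z)\|,\|f^{-1}(z-e)\|\}\geq\|z\|^2/C$ for $\|z\|$ large and $\|e\|\leq1$. Applying this to a term of almost maximal norm gives the first assertion. When the errors tend to $0$ and $\lambda\to\lambda_0$, any limit of such sequences is a bounded orbit of $f_{\lambda_0}$, so it lies in $K\subset U\cap V$. This gives the second assertion, after shrinking $\Lambda_0$.
\end{proof}

Fix $A\geq3$ which bounds the norms and the Lipschitz constants of $Df^{\pm1}$ on $\B_{R+2}$, and put $c:=\frac15\log2$. Let $E^u(z)$ and $E^s(z)$ be the unstable and stable Oseledets spaces of $\mu$. Let $\Pi(z)$ be the projection onto $E^u(z)$ along $E^s(z)$.

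\begin{proposition}\label{tail}
For every $\ell\geq1$,
$$\mu\big\{\|Df^{-\ell}|_{E^u}\|>e^{-c\ell}\big\}+\mu\big\{\|Df^{\ell}|_{E^s}\|>e^{-c\ell}\big\}\leq C\theta^\ell.$$
\end{proposition}

The proof combines a cohomological estimate in the spirit of \cite{DT} with the regularization argument used for measures with H\"older potentials, see \cite{DS10}.

\begin{proof}
By symmetry, we only treat the first term. Write $d:=d_+$. Choose a linear embedding $\varphi:\P^p\to\P^k$ which sends $\C^p$ into $\C^k$ and whose image avoids $I_+$. Then $\varphi_n:=f^n\circ\varphi$ is a holomorphic map of degree $d^n$ on $\P^p$. It embeds $\C^p$, and its image $W_n$ is contained in $V$ for large $n$. Put
$$\omega_n:=\varphi_n^*\omega,\qquad\Theta_n:=\varphi_n^*T_+=\omega_n+\ddc(g\circ\varphi_n),\qquad\sigma:=\Theta_0^p=D^{-n}\Theta_n^p.$$
The probability measure $\sigma$ is carried by $\varphi^{-1}(K_+)$.

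Let $n\geq\ell$ be large and define $v$ on $\C^p$ by
$$e^v\omega_n^p=\omega_{n-\ell}\wedge\omega_n^{p-1}.$$
Then $pe^v$ is at least the squared Fubini-Study norm of $Df^{-\ell}$ on the tangent space of $W_n$. In homogeneous coordinates, $\omega$ is a constant multiple of $i\|Z\|^{-4}\sum\eta_{ab}\wedge\overline\eta_{ab}$, where $\eta_{ab}=Z_adZ_b-Z_bdZ_a$. So $e^v$ is a quotient of two sums of squared moduli of polynomials of degree $O(d^n)$. Therefore $v=v_1-v_2$, where $v_1,v_2$ are p.s.h.\ on $\C^p$ and grow at most like $Cd^n\log\|t\|$.

Put $b:=-\frac\ell2\log d$ and
$$w:=\min\big\{1,\max\{v-b,0\}\big\}=\max\{v_1,v_2+b\}-\max\{v_1,v_2+b+1\}+1.$$
On $\P^p$, the current $\ddc w$ is a difference of two positive closed currents of mass at most $Cd^n$. Consider
$$J_i:=D^{-n}\int w\,\Theta_n^i\wedge\omega_n^{p-i}\in[0,1],\qquad0\leq i\leq p.$$
Since $w\leq e^{v-b}$, a computation in cohomology gives $J_0\leq e^{-b}d^{-\ell}=d^{-\ell/2}$.

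For $0<\delta\leq1$, take a smooth function $g_\delta$ on $\P^k$ with $|g-g_\delta|\leq C\delta^\alpha$ on $\overline V$ and $\|g_\delta\|_{\Cc^2}\leq C\delta^{-2}$. The current $S:=\Theta_n^i\wedge\omega_n^{p-i-1}$ is a product of currents with continuous potentials, so we can integrate by parts:
$$\int w\,\Theta_n\wedge S=\int w\,\varphi_n^*(\omega+\ddc g_\delta)\wedge S+\int\big((g-g_\delta)\circ\varphi_n\big)\,\ddc w\wedge S.$$
Thus $J_{i+1}\leq C\delta^{-2}J_i+C\delta^\alpha$. Optimizing in $\delta$ gives $J_{i+1}\leq CJ_i^{\alpha/(2+\alpha)}$, and hence
$$\sigma\{v\geq b+1\}\leq J_p\leq C\theta^\ell.$$
The set $K_+\cap\overline V$ is bounded, so the Euclidean and Fubini-Study metrics are comparable there. We conclude that $\|Df^{-\ell}|_{TW_n}\|\leq Cd^{-\ell/4}$ outside a set of $\sigma$-measure $C\theta^\ell$. For large $\ell$, this bound is less than $e^{-c\ell}$.

By \cite[Section 5.5]{DS09}, the currents $D^{-n}[W_n]$ converge to $T_-^q$. So $(\varphi_n)_*\sigma=T_+^p\wedge D^{-n}[W_n]$ converges to $\mu$. Lift these measures to the bundle of $p$-planes by means of the tangent spaces of $W_n$, and let $\widehat\mu$ be a limit. It projects to $\mu$, and for each $\ell$ the open set $\{(z,P):\|Df^{-\ell}(z)|_P\|>e^{-c\ell}\}$ has $\widehat\mu$-measure at most $C\theta^\ell$. By the Borel-Cantelli lemma, $\widehat\mu$-almost every plane $P$ is contracted exponentially in the past. So $P=E^u(z)$ almost surely, and the proposition follows.
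\end{proof}

Say that $z$ is \textit{$\ell$-regular} if for all $m\geq\ell$ the norms of $Df^{-m}$ on $E^u(z)$ and on $E^u(f^mz)$, and those of $Df^m$ on $E^s(z)$ and on $E^s(f^{-m}z)$, are at most $e^{-cm}$. Let $\Gamma_\ell$ be the set of $z\in K$ such that $z$ and $f(z)$ are $\ell$-regular. By Proposition \ref{tail},
\begin{equation}\label{gamma}
\mu(\Gamma_\ell)\geq1-C\theta^\ell.
\end{equation}

\begin{lemma}\label{holder}
Let $\ell$ be large and let $y,y'\in K$ be $\ell$-regular. Then $\|\Pi(y)\|\leq A^\ell$. If $\|y-y'\|\leq A^{-4m}$ for some $m\geq\ell$, then $\|\Pi(y)-\Pi(y')\|\leq CA^{2\ell}e^{-2cm}$.
\end{lemma}

\begin{proof}
Let $u\in E^u(y)$ be a unit vector and $s\in E^s(y)$. If $\|s\|\leq2$, then $\|Df^\ell(u+s)\|\geq e^{c\ell}-2e^{-c\ell}\geq1$. So $\|u+s\|\geq A^{-\ell}$ in all cases, which is the first assertion.

For the second one, we have $\|Df^{-m}(y)-Df^{-m}(y')\|\leq mA^{2m}\|y-y'\|\leq e^{-cm}$. Write a unit vector of $E^u(y')$ as $u+s$ with $u\in E^u(y)$ and $s\in E^s(y)$. Then
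$$e^{cm}\|s\|\leq\|Df^{-m}(y)s\|\leq2e^{-cm}+A^\ell e^{-cm}.$$
Hence $\|(I-\Pi(y))\Pi(y')\|\leq CA^{2\ell}e^{-2cm}$. The same argument with $Df^m$ bounds $\Pi(y)(I-\Pi(y'))$. The difference of these two operators is $\Pi(y)-\Pi(y')$, up to sign.
\end{proof}

In particular, $\int\log\|\Pi\|\,d\mu\leq C$. For $z\in\B_R$ and a projection $P$ of rank $p$, let $\tau(z,P)$ be the logarithm of the modulus of the determinant of $Df(z)$ restricted to the range of $P$, computed in orthonormal bases. This function is bounded and Lipschitz, and
\begin{equation}\label{Ltau}
L=\int\tau(z,\Pi(z))\,d\mu(z).
\end{equation}

\section{Estimates on periodic points}\label{s3}

Throughout this section $n$ is large. For $x=(x_j)\in(\C^k)^{\Z/n\Z}$, put
$$\Phi(x):=\big(x_{j+1}-f(x_j)\big)_j,\qquad B_j:=Df(x_j),\qquad B(x):=B_{n-1}\cdots B_0.$$
We use the norm $\max_j\|x_j\|$. The zeros of $\Phi$ are the orbits of the fixed points of $f^n$, and $\det D\Phi(x)=\pm\det(I-B(x))$. By Lemma \ref{bounded}, $\Phi$ is proper over the unit ball. Its degree there is $D^n$.

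Let $\ep:=e^{-\kappa n}$. Suppose that $\|\Phi(x)\|\leq\ep$ and $|\det(I-B(x))|\geq1/2$. Solving the linearized equation gives $\|D\Phi(x)^{-1}\|\leq C_1^n$, with $C_1\geq3$ depending only on $A$ and $k$. We now fix $\kappa\geq1$ large, in terms of $A$ and $k$ only. The inverse function theorem then yields the following property.

\begin{itemize}
\item[(N)] The map $\Phi$ is injective on the ball of center $x$ and radius $C_1^{-2n}$. It has a zero $x^*$ with $\|x-x^*\|\leq C_1^{-3n}$. The eigenvalues of $B(x)$ and $B(x^*)$ can be paired at distance at most $e^{-n}$.
\end{itemize}

Let $\psi$ be a smooth radial p.s.h.\ function on $\C^k$, equal to $\log\|z\|$ for $\|z\|\geq1$, and put $\psi_\ep(z):=\psi(z/\ep)+\log\ep$. The probability measure $(\ddc\psi_\ep)^k$ is supported in $\overline\B_\ep$ and has density at most $C\ep^{-2k}$. Choose $e=(e_j)$ with independent coordinates of this law. Then choose $x$ uniformly among the $D^n$ solutions of $\Phi(x)=e$. We write $\Pr$ and $\E$ for the probability and the expectation. The law of $x$ is invariant under the cyclic shift.

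\begin{lemma}\label{law}
There is $0<\beta\leq1$ such that $x$ can be coupled with a point $y$ of law $\mu$ satisfying $\E\|x_0-y\|\leq Ce^{-\beta n}$.
\end{lemma}

\begin{proof}
Choose $h$ such that $a:=d_+^h$ and $b:=d_-^{n-h}$ are comparable. Then $a^pb^q=D^n$ and $a$ grows exponentially with $n$. Fix all the errors except $e_{h-1}$. Running the recurrence forwards and backwards from $x_0=x_n=z$ gives $f(x_{h-1})=g_+(z)$ and $x_h=g_-(z)$. Here $g_+$ is a composition of $h$ maps and $g_-$ is a composition of $n-h$ maps, equal to $f$ and $f^{-1}$ respectively up to translations of size $\ep$. The remaining equation is $g_-(z)-g_+(z)=e_{h-1}$. So the conditional law of $x_0$ is
$$D^{-n}\big(\ddc\psi_\ep(g_--g_+)\big)^k.$$
It is supported in a fixed compact subset of $U\cap V$.

For $z\in U\cap V$, we have $g_+(z)\in V$ and $g_-(z)\in U$. The H\"older continuity of $g$ on $\overline V$ gives
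$$\log^+\|g_+(z)\|=G^+(g_+(z))+O(1)=aG^+(z)+O(1+a\ep^\alpha),$$
and similarly for $g_-$. Since $\overline U$ and $\overline V$ have no common point at infinity, $1+\|g_--g_+\|$ is comparable to $1+\|g_-\|+\|g_+\|$. Therefore, on $U\cap V$,
\begin{equation}\label{pot}
a^{-1}\psi_\ep(g_--g_+)=\max\{G^+,tG^-\}+O(n/a+\ep^\alpha),\qquad t:=b/a.
\end{equation}

Write $X:=T_+$, $Y:=tT_-$ and $Z:=\ddc\max\{G^+,tG^-\}$. B\l ocki's identity \cite{Bl} for the maximum of two continuous p.s.h.\ functions reads
$$Z^k=Z\wedge\sum_{i=0}^{k-1}X^i\wedge Y^{k-1-i}-\sum_{i=1}^{k-1}X^i\wedge Y^{k-i}.$$
As $G^+$ vanishes on the support of $X^p$, we have $Z\wedge X^p=Y\wedge X^p$. Likewise $Z\wedge Y^q=X\wedge Y^q$. Each term of the first sum contains $X^p$ or $Y^q$. After substitution, all terms cancel except one, and $Z^k=X^p\wedge Y^q=t^q\mu$.

Note that $D^{-n}a^kt^q=1$. By \eqref{pot} and the Chern-Levine-Nirenberg inequality, there is $0<\beta\leq1$ such that
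$$\big|\E\chi(x_0)-\lp\mu,\chi\rp\big|\leq Ce^{-2\beta n}\|\chi\|_{\Cc^2}$$
for all test functions $\chi$. Convolution at the scale $e^{-\beta n}$ gives the bound $Ce^{-\beta n}$ for $1$-Lipschitz functions. The lemma follows from the Kantorovich-Rubinstein duality.
\end{proof}

Fix an integer $N$ with $e^{cN}\geq A^{50}$. Put
$$\ell:=\lfloor\iota n\rfloor,\qquad\eta:=A^{-5N\ell},\qquad M:=A^{6\ell}.$$
The small constant $\iota>0$ will be chosen in Proposition \ref{periodic}. For now we only require $\eta\geq e^{-\beta n/2}$. We say that $x$ is \textit{$r$-good} if $\|\Phi(x)\|\leq\ep$ and there are points $y_j\in\Gamma_\ell$ with $\|x_j-y_j\|<r$ for all $j$.

\begin{lemma}\label{dichotomy}
If $x$ is $2\eta$-good, there are unique projections $P_j$ of rank $p$ such that $B_jP_j=P_{j+1}B_j$ and
\begin{equation}\label{dich}
\|B_{j+m-1}\cdots B_j(I-P_j)\|+\|B_{j-m}^{-1}\cdots B_{j-1}^{-1}P_j\|\leq Me^{-cm/2}\qquad\text{for }m\geq0.
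\end{equation}
They satisfy $\|P_j-\Pi(y_j)\|\leq e^{-\ell}$. In particular, $B(x)$ has $p$ eigenvalues of modulus at least $e^{cn/2}$ and $q$ eigenvalues of modulus at most $e^{-cn/2}$.
\end{lemma}

\begin{proof}
Put $\Pi_j:=\Pi(y_j)$. We have $\|f(y_j)-y_{j+1}\|\leq5A\eta$. Lemma \ref{holder} with $m=N\ell$ gives $\|\Pi(f(y_j))-\Pi_{j+1}\|\leq A^{-97\ell}$. Since $\Pi$ is equivariant, it follows that $\|\Pi_{j+1}B_j-B_j\Pi_j\|\leq A^{-96\ell}$. So the matrices
$$B_j':=\Pi_{j+1}B_j\Pi_j+(I-\Pi_{j+1})B_j(I-\Pi_j)$$
satisfy $\|B'_j-B_j\|\leq A^{-94\ell}$ and $B_j'\Pi_j=\Pi_{j+1}B'_j$.

The product $B'_{j+\ell-1}\cdots B'_j$ is within $A^{-90\ell}$ of $Df^\ell(y_j)$. Hence it contracts $\ker\Pi_j$ by a factor $2e^{-c\ell}$. The same is true for the backward product on the range of $\Pi_j$. Cutting an arbitrary product into blocks of length $\ell$, we obtain \eqref{dich} for $B_j'$ and $\Pi_j$, with $A^{5\ell}e^{-2cm/3}$ on the right hand side.

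This means that the operator $(\xi_j)\mapsto(\xi_{j}-B'_{j-1}\xi_{j-1})$ on bounded sequences indexed by $\Z$ is invertible, and that the kernel of its inverse is bounded by $A^{5\ell}e^{-2c|i-j|/3}$. By a Neumann series, the operator associated with $(B_j)$ is also invertible. The kernel of its inverse differs from the previous one by at most $CA^{-84\ell}e^{-c|i-j|/2}$. Its diagonal entries are the projections $I-P_j$, and its other entries are, up to sign, the products in \eqref{dich}. The estimates follow. Finally, $P_0$ is the spectral projection of $B(x)$ for the eigenvalues outside the unit circle, which gives the uniqueness.
\end{proof}

The next lemma recognizes Green saddles from the mass of the Bowen balls
$$\Bc_T(x,\rho):=\big\{z:\|f^j(z)-f^j(x)\|<\rho\ \text{ for }0\leq j\leq T\big\}.$$
For a saddle $x$, we denote by $\Pi(x)$ the projection onto its unstable space along its stable space.

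\begin{lemma}\label{bowen}
Let $x$ be a saddle. Assume that for some $M\geq1$ and $a>0$, the points $x_j:=f^j(x)$ satisfy
$$\|Df^m(x_j)(I-\Pi(x_j))\|+\|Df^{-m}(x_j)\Pi(x_j)\|\leq Me^{-am}\qquad\text{for }m\geq0.$$
There is a constant $C$, depending on $a$ but not on $x$ or $M$, with the following properties.
\begin{enumerate}
\item If $x$ is not Green, then $\mu\big(\Bc_T(x,1/(CM^4))\big)\leq CD^{-T}e^{-\alpha aT/2}$ for all $T$.
\item If $x$ is a fixed Green saddle, then $\liminf D^T\mu(\Bc_T(x,\rho))>0$ for every $\rho>0$. Moreover, $x$ and the supports of $m^u$ and $m^s$ are contained in $\supp(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Perron's parametrization of the orbit segments $z_j=x_j+\xi_j$, $0\leq j\leq T$. Put $P_j:=\Pi(x_j)$, $s:=(I-P_0)\xi_0$ and $t:=P_T\xi_T$. The orbit equation is equivalent to
$$\xi_j=Df^j(x_0)s+Df^{j-T}(x_T)t+\sum_{i=1}^TS(j,i)\big(f(x_{i-1}+\xi_{i-1})-x_i-Df(x_{i-1})\xi_{i-1}\big).$$
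Here $S(j,i)$ equals $Df^{j-i}(x_i)(I-P_i)$ for $j\geq i$ and $-Df^{j-i}(x_i)P_i$ for $j<i$.

Let $r\leq1/(CM^3)$ and $\|s\|,\|t\|<r$. The right hand side is a contraction of the set $\{\max\|\xi_j\|\leq4Mr\}$. So it has a unique fixed point there, which is holomorphic in $(t,s)$. Since $\|S(j,i)\|\leq Me^{-a|i-j|}$, two solutions in this set satisfy
\begin{equation}\label{shadow}
\|\xi_j-\xi_j'\|\leq2M\big(e^{-aj/2}\|s-s'\|+e^{-a(T-j)/2}\|t-t'\|\big).
\end{equation}
The same equations on half-lines give parametrizations $\phi^s(s)$ and $\phi^u(t)$ of the local stable manifold of $x_0$ and of the local unstable manifold of $x_T$. By \eqref{shadow},
$$\|z_0(t,s)-\phi^s(s)\|\leq e^{-aT/2}\qquad\text{and}\qquad\|z_T(t,s)-\phi^u(t)\|\leq e^{-aT/2}.$$

The map $z_T$ is injective, hence biholomorphic onto its image. Since $G^-(z_0)=d_-^TG^-(z_T)$, we have
$$D^Tz_T^*\mu=\big(\ddc G^+(z_T)\big)^p\wedge\big(\ddc G^-(z_0)\big)^q.$$
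The two potentials are within $Ce^{-\alpha aT/2}$ of $G^+(\phi^u(t))$ and $G^-(\phi^s(s))$. Rescale $(t,s)$ to a product of unit balls and apply the Chern-Levine-Nirenberg inequality. For a test function $\chi$ supported in a fixed compact subset of this product, we get
\begin{equation}\label{product}
\big|\big\lp D^Tz_T^*\mu-m^u\otimes m^s,\chi(t/r,s/r)\big\rp\big|\leq C\|\chi\|_{\Cc^2}\,e^{-\alpha aT/2}.
\end{equation}

Points of $\Bc_T(x,r/2M)$ have coordinates $\|s\|,\|t\|<r/2$. As $\mu$ is invariant, \eqref{product} gives (1).

If $x$ is a fixed Green saddle, the supports of $m^u$ and $m^s$ are non-empty and invariant, so they contain $x$. The first assertion of (2) follows from \eqref{product} with $r$ small. Now let $\phi^u(t)$ belong to the support of $m^u$. By \eqref{product}, any neighborhood of $(t,0)$ has positive measure for $z_T^*\mu$ when $T$ is large. Therefore $\phi^u(t)\in\supp(\mu)$. By invariance, the whole support of $m^u$ is in $\supp(\mu)$. The case of $m^s$ is the same.
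\end{proof}

We can now prove the main estimate. For a function $h$, let $\|h\|_{\rm Lip}$ be the sum of its sup-norm and its Lipschitz constant.

\begin{proposition}\label{periodic}
For $\iota$ small enough, the following holds.
\begin{enumerate}
\item There is an invariant set $\Pc_n$ of fixed points of $f^n$ which are Green saddles with $2\eta$-good orbits, such that for every bounded Lipschitz function $h$,
$$\Big|D^{-n}\sum_{x\in\Pc_n}h(x,\Pi(x))-\int h(z,\Pi(z))\,d\mu(z)\Big|\leq C\theta^n\|h\|_{\rm Lip}.$$
In particular, $\#\Pc_n\geq(1-C\theta^n)D^n$.
\item We have $\E\big|\log|\det(I-B(x))|\big|\leq Cn^2$ and $\big|\E\log|\det(I-B(x))|-nL\big|\leq C\theta^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the coupling of Lemma \ref{law}. By \eqref{gamma} and Markov's inequality, we have $y\in\Gamma_\ell$ and $\|x_0-y\|<\eta$ outside an event of probability $C\theta^\ell+Ce^{-\beta n}/\eta$. By shift invariance, the same bound holds at each time $j$. So there is an event $\mathcal G$ of probability at least $1-C\theta^n$ on which $x$ is $\eta$-good with $y_0=y$. From here on, $\theta$ depends on $\iota$.

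\smallskip
\textit{Proof of (2).} On $\mathcal G$, Lemma \ref{dichotomy} gives
$$\log|\det(I-B(x))|=\sum_j\tau(x_j,P_j)+O(e^{-cn/2}),$$
and $\tau(x_0,P_0)=\tau(y,\Pi(y))+O(e^{-\ell})$. By shift invariance and \eqref{Ltau}, the contribution of $\mathcal G$ to the expectation is $nL+O(n\theta^n)$.

Outside $\mathcal G$, the upper bound $\log|\det(I-B(x))|\leq Cn$ is clear. For a lower bound, note that the density of the law of $x$ is at most $(C\ep^{-2k})^n|\det(I-B(x))|^2$, and that this law is supported in $(\B_R)^n$. Hence
$$\Pr\big\{|\det(I-B(x))|\leq t\big\}\leq t^2e^{Cn^2}.$$
So the complement of $\mathcal G$ contributes $O(n^2\theta^n)$. This proves (2).

\smallskip
\textit{Proof of (1).} Let $\Pc'_n$ be the set of fixed points of $f^n$ whose orbits are $2\eta$-good. They are saddles, so they have multiplicity one. On $\mathcal G$, property (N) gives a periodic orbit $x^*$. It is $2\eta$-good with the same points $y_j$, and thus $\|\Pi(x^*_0)-\Pi(y)\|\leq e^{-\ell}$.

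For each fixed $e$, the map $x\mapsto x^*$ is injective by (N). So the law of $x_0^*$ on $\mathcal G$ is bounded above by $D^{-n}\sum_{\Pc'_n}\delta_x$. The first measure has mass at least $1-C\theta^n$ and the second has mass at most $1$. Hence they differ by at most $C\theta^n$ in total variation. This proves the estimate in (1) with $\Pc'_n$ in place of $\Pc_n$.

It remains to show that the set $\mathcal N$ of non-Green points in $\Pc'_n$ has cardinality at most $C\theta^nD^n$. We can then take $\Pc_n:=\Pc'_n\setminus\mathcal N$. Put
$$T:=\Big\lfloor\frac{\beta n}{4\log A}\Big\rfloor\qquad\text{and}\qquad\rho:=A^{-25\ell}.$$
Let $\mathcal S\subset\mathcal N$ be a maximal subset whose points are $\rho$-separated by the iterates $f^j$, $0\leq j\leq T$.

We bound $\#\mathcal S$ by Gromov's argument \cite{Gr}. Consider the manifold $\{(z,f(z),\dots,f^T(z))\}$. By Lelong's inequality, its part in $(\B_{R+1})^{T+1}$ has volume at least $\rho^{2k}\#\mathcal S/C$. This volume is also at most $C$ times the sum of the $(T+1)^k$ integrals
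$$\int_{\C^k}(f^{j_1})^*\omega\wedge\dots\wedge(f^{j_k})^*\omega,\qquad0\leq j_i\leq T.$$
Order the $j_i$ increasingly and change variables by $f^{j_q}$. By B\'ezout's theorem, such an integral is at most $d_-^{qj_q}d_+^{p(T-j_q)}=D^T$. So $\#\mathcal S\leq C\rho^{-2k}T^kD^T$.

Let $\mathcal Y$ be the union of the sets $\Bc_T(x,2\rho)$ for $x\in\mathcal S$. Lemma \ref{bowen}(1) with $a=c/2$ gives
$$\mu(\mathcal Y)\leq C\rho^{-2k}T^ke^{-\alpha cT/4}.$$
If $x_0^*\in\mathcal N$ and $\|x_0^*-y\|\leq\rho A^{-T}$, then $y\in\mathcal Y$. By Markov's inequality again,
$$D^{-n}\#\mathcal N\leq\mu(\mathcal Y)+Ce^{-\beta n}A^T\rho^{-1}+C\theta^n.$$
Since $T$ is proportional to $n$ and does not depend on $\iota$, the right hand side is exponentially small when $\iota$ is small enough.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{lyap}]
The statement is local, so we work in $\Lambda_0$. The fixed points of $f_\lambda^n$ form a complete intersection which is finite over $\Lambda$. Hence $Q_n$ is holomorphic and $L_n$ is p.s.h. Averaging over the unit circle, as in \cite{BB}, Jensen's formula shows that $nD^nL_n$ is the sum of $\log^+|\zeta|$ over all the eigenvalues $\zeta$ at all the fixed points of $f^n$.

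Each fixed point contributes at most $Cn$ to this sum. A saddle $x$ contributes $\sum_{j=0}^{n-1}\tau(f^j(x),\Pi(f^j(x)))$. So Proposition \ref{periodic}(1) and \eqref{Ltau} give $|L_n-L|\leq C\theta^n$. It follows that $L$ is continuous and p.s.h. The convergence of the currents follows from the Poincar\'e-Lelong formula.

Now let $\|\lambda-\lambda'\|\leq\ep/C$. The orbit of a point $x\in\Pc_n(\lambda)$ satisfies $\|\Phi_{\lambda'}(x)\|\leq\ep$. As $\kappa$ is large, the eigenvalues of $B(x)$ move by at most $e^{-n}$ when $\lambda$ is replaced by $\lambda'$. So (N) applies to $f_{\lambda'}$. It gives an injective map from $\Pc_n(\lambda)$ to the set of fixed points of $f_{\lambda'}^n$, which moves the eigenvalues by at most $2e^{-n}$. Therefore $|L_n(\lambda)-L_n(\lambda')|\leq C\theta^n$, and hence $|L(\lambda)-L(\lambda')|\leq C\theta^n$. Since $\ep=e^{-\kappa n}$ and $n$ is an arbitrary large integer, $L$ is H\"older continuous.
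\end{proof}

We prove two propositions before Theorem \ref{main}. The first one counts ramified sheets, as in the classical constructions of inverse branches.

\begin{proposition}\label{web}
Let $\Delta\Subset\Delta'$ be two discs in a holomorphic curve in $\Lambda_0$. If $L$ is harmonic on $\Delta'$, then $\Delta$ carries an equilibrium web.
\end{proposition}

\begin{proof}
For $e$ as in Section \ref{s3}, put
$$X_e:=\{(\lambda,x):\lambda\in\Delta',\ \Phi_\lambda(x)=e\}\qquad\text{and}\qquad\delta_e(\lambda):=\prod_{\Phi_\lambda(x)=e}\det\big(I-B_\lambda(x)\big).$$
The curve $X_e$ is a ramified cover of $\Delta'$ of degree $D^n$, and $\delta_e$ is holomorphic. By Sard's theorem, $X_e$ is smooth for almost every $e$. In that case the form $d\lambda/\det D\Phi_\lambda$ is holomorphic and nowhere zero on $X_e$. So the number of zeros of $\delta_e$ in $\Delta$ is the total ramification $r_e$ of $X_e$ over $\Delta$.

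By Proposition \ref{periodic}(2), we have $\E\log|\delta_e|=nD^nL+O(\theta^nD^n)$ uniformly on $\Delta'$. Take a test function $\chi\geq0$ on $\Delta'$ which is equal to $1$ on $\Delta$. Since $L$ is harmonic,
$$\E\,r_e\leq\int\E\log|\delta_e|\ \ddc\chi\leq C\theta^nD^n.$$
By the Riemann-Hurwitz formula, a connected cover of a disc of degree $m\geq2$ has ramification at least $m-1\geq m/2$. Hence at least $D^n-2r_e$ components of $X_e$ over $\Delta$ are graphs $(\gamma_j)_{j\in\Z/n\Z}$.

Let $\Mc_n$ be the expectation of $D^{-n}\sum\delta_{\gamma_0}$, where the sum runs over these graphs. It is a measure of mass at least $1-C\theta^n$ on the compact set of holomorphic maps $\Delta\to\overline\B_R$. Its image under evaluation at $\lambda$ is bounded above by the law of $x_0$ for $f_\lambda$, which converges to $\mu_\lambda$ by Lemma \ref{law}. Moreover, $\gamma_1$ has the same law as $\gamma_0$, and $\|\gamma_1-f\gamma_0\|\leq\ep$. So any limit of $\Mc_n$ is an equilibrium web.
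\end{proof}

\begin{proposition}\label{persist}
If a connected parameter manifold $O$ carries an equilibrium web, then every Green saddle extends to a graph over $O$ which is a Green saddle at every parameter.
\end{proposition}

\begin{proof}
Let $\Mc$ be the web and $\Kc$ its support. The compact set $\Kc$ is invariant under $f^{\pm1}$, and $\{\gamma(\lambda):\gamma\in\Kc\}=\supp(\mu_\lambda)$ for every $\lambda$. Let $x_0$ be a Green saddle at a parameter $\lambda_0$. Replacing $f$ by an iterate, we can assume that $x_0$ is fixed.

By Lemma \ref{bowen}(2), there is $x\in\Kc$ with $x(\lambda_0)=x_0$. Since $\Kc$ is equicontinuous, the full orbit of $x(\lambda)$ stays close to $x_0$ for $\lambda$ close to $\lambda_0$. So $x(\lambda)$ is the hyperbolic continuation of $x_0$ there. By analytic continuation, $fx=x$ on $O$. Let $\Omega$ be the connected component containing $\lambda_0$ of the open set where $x(\lambda)$ is hyperbolic. On $\Omega$, the point $x(\lambda)$ is a saddle.

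\smallskip
\textit{Step 1: transport of Bowen balls.} For $\lambda_1\in\Omega$ and a compact set $Q\subset O$, we claim that there are positive constants $\rho,a,C$ such that for $\gamma\in\Kc$ and all $T$,
\begin{equation}\label{transport}
\gamma(\lambda_1)\in\Bc_T(x(\lambda_1),\rho)\quad\Longrightarrow\quad\sup_Q\|f^j\gamma-x\|\leq Ce^{-a\min\{j,T-j\}}\quad\text{for }0\leq j\leq T.
\end{equation}
Indeed, by equicontinuity, the orbit segment of $\gamma(\lambda)$ stays within $2\rho$ of $x(\lambda)$ for all $\lambda$ in a small ball around $\lambda_1$. If $\rho$ is small, \eqref{shadow} gives an estimate of the required form on this ball. The maps $f^j\gamma-x$ are locally uniformly bounded on $O$. So the two-constants theorem propagates the estimate to $Q$, with a smaller exponent.

\smallskip
\textit{Step 2: $x(\lambda_1)$ is Green for every $\lambda_1\in\Omega$.} By Lemma \ref{bowen}(2), the set of $\gamma\in\Kc$ with $\gamma(\lambda_0)\in\Bc_T(x_0,\rho)$ has $\Mc$-measure at least $D^{-T}/C$ for large $T$. Apply \eqref{transport} at $\lambda_0$, with $Q=\{\lambda_1\}$. Given $\rho'>0$, there is $T_0$ independent of $T$ such that these graphs satisfy $f^{T_0}\gamma(\lambda_1)\in\Bc_{T-2T_0}(x(\lambda_1),\rho')$. Thus
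$$\mu_{\lambda_1}\big(\Bc_{T-2T_0}(x(\lambda_1),\rho')\big)\geq D^{-T}/C.$$
By Lemma \ref{bowen}(1), the saddle $x(\lambda_1)$ is Green.

\smallskip
\textit{Step 3: $\Omega=O$.} Fix a compact set $Q\subset O$ containing $\lambda_0$. Let $a$ be the exponent in \eqref{transport} for the pair $(\lambda_0,Q)$. Take $\lambda_1\in\Omega\cap Q$ and a point $z$ in the support of the measure $m^u$ of $x(\lambda_1)$. By Step 2 and Lemma \ref{bowen}(2), we have $z=\gamma(\lambda_1)$ for some $\gamma\in\Kc$.

The backward orbit of $z$ converges to $x(\lambda_1)$. Applying \eqref{transport} at $\lambda_1$ to long segments of this orbit, we get $f^{-j}\gamma(\lambda_0)\to x_0$. We can therefore apply \eqref{transport} at $\lambda_0$, and we obtain
$$\|f_{\lambda_1}^{-j}(z)-x(\lambda_1)\|=O(e^{-aj}).$$
The exponent $a$ here does not depend on $\lambda_1$.

Suppose that $Df_{\lambda_1}(x(\lambda_1))$ has an eigenvalue $\zeta$ with $0<\log|\zeta|<a$. Then the points satisfying the last estimate lie in a strong unstable manifold, which is a complex submanifold of $W^u(x(\lambda_1))$ of dimension less than $p$. The non-zero measure $m^u$ would be carried by this submanifold. This is impossible, since $m^u$ is the Monge-Amp\`ere measure of a continuous function.

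The same argument applies to the stable eigenvalues. Hence all the eigenvalues of $x$ satisfy $\big|\log|\zeta|\big|\geq a$ on $\Omega\cap Q$. As $Q$ is arbitrary, $\Omega$ is closed in $O$, and so $\Omega=O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication $(2)\Rightarrow(3)$ is Proposition \ref{persist}.

\smallskip
$(1)\Rightarrow(3)$. Let $O\Subset\Lambda_0$ be a small ball in a chart of $\Lambda$. By Proposition \ref{web}, the intersection of $O$ with any complex line carries a web. By Proposition \ref{persist}, a Green saddle at a point of $O$ can be followed, as a Green saddle, along every segment in $O$. By the implicit function theorem, these continuations form a holomorphic graph over $O$. So the Green saddles of a given period form an unramified covering of $\Lambda$. This covering is trivial because $\Lambda$ is simply connected.

\smallskip
$(3)\Rightarrow(4)$. Extend the points of $\Pc_n$, at some parameter, to graphs over $\Lambda$.

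\smallskip
$(4)\Rightarrow(1)$ and $(2)$. The graphs in (4) are pairwise disjoint, since hyperbolic periodic points have multiplicity one. Adding their iterates, we can assume that they form an invariant set. Along each of them, the product of the expanding eigenvalues is a holomorphic function without zeros. Hence $L_n$ is the sum of a pluriharmonic function and a term which tends to $0$ locally uniformly. By Theorem \ref{lyap}, $L$ is pluriharmonic.

By Lemma \ref{bounded}, all these graphs lie in a compact subset of $\Oc(\Lambda,\C^k)$. Take a limit of their normalized counting measures. It is invariant, and by Proposition \ref{periodic}(1) its image at each $\lambda$ is $\mu_\lambda$. So it is an equilibrium web.
\end{proof}

For Theorem \ref{motion}, we need the following observation, which goes back to \cite{BD} in dimension 2.

\begin{lemma}\label{cross}
Let $\gamma\neq\gamma'$ be two graphs with relatively compact full orbits in $\Oc(\Lambda,\C^k)$. If $\gamma(\lambda_1)=\gamma'(\lambda_1)$, there is a non-zero tangent vector $v$ at this point such that $(Df_{\lambda_1}^jv)_{j\in\Z}$ is bounded.
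\end{lemma}

\begin{proof}
Restrict to a disc through $\lambda_1$, with coordinate $\zeta$ centered at $\lambda_1$, on which the graphs differ. Write $\gamma'-\gamma=v\zeta^m+O(\zeta^{m+1})$ with $v\neq0$. Then $f^j\gamma'-f^j\gamma=(Df^j_{\lambda_1}v)\zeta^m+O(\zeta^{m+1})$. The conclusion follows from Cauchy's estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{motion}]
(a) Fix $\lambda_0$. Since $\mu_{\lambda_0}$ is hyperbolic, almost every point has no vector as in Lemma \ref{cross}. So at most one graph with relatively compact orbit passes through such a point. Any web is the image of $\mu_{\lambda_0}$ under the map which assigns this graph to the point. Hence the web $\Mc$ is unique.

By Lemma \ref{cross}, it now suffices to show that for almost every $\gamma$, there is no bounded non-zero vector orbit at $\gamma(\lambda)$ for \emph{any} $\lambda$. Using a countable cover, we only need to consider $\lambda$ near $\lambda_0$. Let $O$ be a small ball centered at $\lambda_0$. We extend the points of $\Pc_n(\lambda_0)$ to graphs $x$. The projections $\Pi_x(\lambda):=\Pi(x(\lambda))$ are holomorphic in $\lambda$.

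We first check that $\|\Pi_x\|\leq C^n$ on $O$. Minus the logarithm of the spectral radius of $Df^n(x)(I-\Pi_x)$ is a positive superharmonic function of $\lambda$. By the proof of Theorem \ref{lyap}, it is at least $1$ on the ball of center $\lambda_0$ and radius $\ep/C$. The mean value inequality shows that it is at least $C^{-n}$ on $O$. The same holds for $Df^{-n}(x)\Pi_x$. So all the eigenvalues are at distance at least $C^{-n}$ from the unit circle, and the Cauchy formula for $\Pi_x$ gives the bound.

For each $\lambda\in O$, the points $x(\lambda)$ form a set which differs from $\Pc_n(\lambda)$ by at most $C\theta^nD^n$ elements. Apply Proposition \ref{periodic}(1) to $h(z,P):=\min\{\log^+\|P\|,Cn\}$. We find that the average over $x$ of $\log\|\Pi_x(\lambda)\|$ is bounded independently of $n$ and $\lambda$. These functions of $\lambda$ are p.s.h.\ and non-negative. By the submean inequality, the laws of the pairs $(x,\Pi_x)$ are tight in the space of holomorphic maps on $O$.

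Take a limit of these laws. Its first marginal is the restriction of $\Mc$ to $O$. By Proposition \ref{periodic}(1), for each $\lambda$ the second component at $\lambda$ is almost surely the Oseledets projection at $\gamma(\lambda)$. Using a countable dense set of parameters, we see that this component is determined by $\gamma$ and is equivariant. Denote it by $\Pi_\gamma$ and put
$$N_\gamma(\lambda):=\sup_{m\geq0}e^{cm/2}\Big(\big\|Df_\lambda^m(\gamma(\lambda))(I-\Pi_\gamma(\lambda))\big\|+\big\|Df_\lambda^{-m}(\gamma(\lambda))\Pi_\gamma(\lambda)\big\|\Big)\geq1.$$
By \eqref{gamma} and Lemma \ref{holder}, we have $\int\log N_\gamma(\lambda)\,d\Mc(\gamma)\leq C$ for every $\lambda\in O$. So $\log N_\gamma$ is integrable on $O$ for almost every $\gamma$. The logarithm of each term in the supremum is p.s.h. Hence $N_\gamma$ is bounded on a smaller ball $O'$.

By Poincar\'e recurrence, $\sup_{O'}N_{f^m\gamma}$ stays bounded along a sequence $m\to+\infty$ and along a sequence $m\to-\infty$. Let $v$ be a vector at $\gamma(\lambda)$ with bounded orbit, where $\lambda\in O'$. Along the first sequence,
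$$\Pi_\gamma v=Df^{-m}\,\Pi_{f^m\gamma}\,Df^mv\longrightarrow0.$$
The second sequence gives $(I-\Pi_\gamma)v=0$. So $v=0$, and (a) is proved.

\smallskip
(b) Let $x$ be the graph of a Green saddle, which we can assume to be fixed. Let $z_0$ be a transverse homoclinic point of $x(\lambda_0)$. By the shadowing lemma, there are periodic points $y_T\to z_0$ of period $2T$ which follow the orbit of $z_0$ from time $-T$ to time $T$. They are saddles homoclinically related to $x(\lambda_0)$.

By the inclination lemma, $W^u(y_T)$ contains discs converging to the local unstable manifold of $x(\lambda_0)$, and likewise for the stable manifolds. Since $G^\pm$ are continuous, the Monge-Amp\`ere measures on these discs converge. So $y_T$ is Green, and it extends to a graph of saddles over $\Lambda$.

Near $\lambda_0$, the hyperbolic set formed by $x(\lambda_0)$ and the orbit of $z_0$ has a continuation, and the orbits of the graphs $y_T$ converge to it. By Vitali's theorem, $y_T$ converges on $\Lambda$ to a graph $z$, and $f^{\pm j}z\to x$. For the same reason, the orbit of $y_T$ converges to the closure of the orbit of $z$ in $\Oc(\Lambda,\C^k)$. By Lemma \ref{cross}, $z$ does not meet $x$. So $z(\lambda)$ is a homoclinic point for every $\lambda$.

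The parameters at which $z(\lambda)$ is not transverse form a proper analytic subset $\Sigma$ of $\Lambda$. Outside $\Sigma$, the closure of the orbit of $z(\lambda)$ is a hyperbolic set. Therefore, the holomorphic maps $\lambda\mapsto\Pi(y_T(\lambda))$ converge locally uniformly on $\Lambda\setminus\Sigma$ to the projection onto $T_zW^u(x)$ along $T_zW^s(x)$. By the maximum principle, they are also locally uniformly bounded near $\Sigma$. So the angle between these two tangent spaces is locally bounded below, and $\Sigma$ is empty.
\end{proof}

\begin{remark}\rm
By Theorem \ref{motion}(b), a parameter at which a transverse homoclinic point of a Green saddle turns into a tangency belongs to the bifurcation locus. For moderately dissipative maps of $\C^2$, tangencies are dense in that locus \cite{DL}. We do not prove such a converse for $k\geq3$. Our arguments also concern only the sum of the positive exponents, and say nothing about the continuity of each of them.
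\end{remark}

\end{document}
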